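\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}

\title{On negative association and sub-Poissonianity\\ of the lattice Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the lattice Coulomb gas in dimension $d\ge3$ is negatively associated at high temperature. The threshold depends only on the dimension and on the maximal occupancy of a site. It does not depend on the domain, the number of particles or the external field. The corresponding Gibbs point processes are therefore smaller than the Poisson process of the same mean measure in the directionally convex ($dcx$) order. We also obtain that density correlations are non-positive at all distances, that a pinned charge is screened by exactly one hole, and that there are stationary sub-Poisson Coulomb gases of every admissible density. The main tool is a new inequality of Griffiths type for sines and cosines of the Gaussian free field. We prove it by folding the field under the infinite dihedral group and absorbing the vortices into a polymer partition function, which we show to be positive.
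\end{abstract}

\section{Introduction}

A Gibbs point process (pp) with a repulsive potential is the usual model of a pattern that clusters less than the Poisson pp. B{\l}aszczyszyn and Yogeshwaran~\cite{BY} gave precise meanings to ``clustering less'': the directionally convex ($dcx$) order, negative association (NA), and the weaker comparison of void probabilities and moment measures. They verified such comparisons for perturbed lattices and determinantal pp, and left the case of Gibbs pp as an open direction.

Since then, NA has been proved for determinantal pp~\cite{Gh,Ly} and for certain mixed sampled pp~\cite{LS}; see also~\cite{LSY}. Interacting gases are harder, because repulsion does not by itself produce negative dependence. Two particles that are repelled by a third one tend to be positively correlated, and at low temperature this leads to crystalline order. The main general method for proving NA uses real stable polynomials~\cite{BBL}, and requires an algebraic structure that a given potential rarely provides.

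The Coulomb gas is the natural candidate. The Ginibre pp, a basic example in~\cite{BY}, is the planar Coulomb gas at one special temperature. In any dimension, the Debye--H\"uckel approximation predicts that at high temperature a charge lowers the density at \emph{all} distances. Rigorous work has concentrated on the decay of the correlations rather than on their sign. Exponential decay in the Debye regime is due to Brydges~\cite{Br}, Brydges and Federbush~\cite{BF} and, for jellium, Imbrie~\cite{Im}. Boursier and Lebl\'e~\cite{BL} have recently proved it for the planar one-component plasma at high temperature. The correlation inequalities of Fr\"ohlich and Park~\cite{FP} need charge symmetry, which an external field or a neutralizing background destroys. We know of no earlier result that gives the sign of the density correlations of a one-component Coulomb gas at all distances in dimension $d\ge3$.

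In this paper we prove that the lattice Coulomb gas in dimension $d\ge3$ is NA at high temperature, in every external field and at every density (Theorem~\ref{t.main}). Hence it is $dcx$ smaller than the Poisson pp (Corollary~\ref{c.dcx}). Simple examples show that a statement valid in all fields needs the high temperature, a short-distance cutoff such as the lattice, and an interaction of infinite range. We do not treat the continuum gas without cutoff.

The proof starts with Ginibre's duplication of variables~\cite{Gi}. This reduces the sign of pair correlations to the positivity of expectations of products of sines and cosines of a Gaussian free field. For the XY model such positivity is classical, and one proof regards the signs of the sine and of the cosine as two Ising spins~\cite{Mo,Du}; see the survey~\cite{BLU}. Reflections and heat kernels play a similar role for the Villain model in the work of Dub\'edat and Falconet~\cite{DF}. The free field modulo $2\pi$ is the Villain model~\cite{Vi} with its vortices removed. Removing them is not harmless: Newman and Wu~\cite{NW} showed that the Lee--Yang property of the Villain model can fail for the free field. Our new step shows that, at small variance, the removal of the vortices preserves the sign of every term of the expansion in the two Ising spins. An argument of Feder and Mihail~\cite{FM} then leads from pairs to NA.

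\paragraph{Paper organization} Section~\ref{s.notions} fixes the notation and defines the gas. In Section~\ref{s.main} we state the main theorem, deduce it from the inequality for the free field, and give the comparison with the Poisson pp and the counterexamples. The inequality itself is proved in Section~\ref{s.field}. Section~\ref{s.app} contains applications and open problems. Three auxiliary lemmas are proved in the Appendix.

\section{Notions, notation and basic facts}\label{s.notions}

Throughout, $d\ge3$ and $M\ge1$ are fixed integers. The constants $c,C\in(0,\infty)$ depend only on $d$ and $M$ and may change from line to line.

\paragraph{Directionally convex ordering}
A function on $\mR^k$ is $dcx$ if all its second differences in coordinate directions, mixed or not, are non-negative. We write $\Phi_1\le_{dcx}\Phi_2$ if
\[
\sE f(\Phi_1(B_1),\dots,\Phi_1(B_k))\le \sE f(\Phi_2(B_1),\dots,\Phi_2(B_k))
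\]
for all bounded Borel sets (bBs) $B_l$ and all $dcx$ functions $f$ for which the expectations are finite. A pp is \emph{sub-Poisson} if it is $dcx$ smaller than the Poisson pp of the same mean measure.

We use two facts from~\cite{BY}. First, a sub-Poisson pp is \emph{weakly sub-Poisson}: its void probabilities and factorial moment measures are at most those of this Poisson pp. Second, suppose that each site of a lattice is independently replaced by a random number of independently displaced copies. The resulting pp increases in $dcx$ order when these numbers increase in convex order \cite[Section~4.1]{BY}.

\paragraph{Negative association}
A family of random variables is NA if $\Cov(F,F')\le0$ for all bounded increasing functions $F,F'$ of disjoint finite subfamilies. A pp is NA if its counts in disjoint bBs are NA. A union of independent NA families is NA, and so are the indicators of disjoint events~\cite{JP}. For $\{0,1\}$-valued families, NA clearly passes to weak limits.

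\paragraph{Lattice Coulomb gas}
Put $\lambda(\xi)=2\sum_{j=1}^d(1-\cos\xi_j)$. The Coulomb potential on $\mZ^d$ is the Green function of the lattice Laplacian,
\[
G(x)=\int_{[-\pi,\pi]^d}\frac{\cos(\xi\cdot x)}{\lambda(\xi)}\,\frac{d\xi}{(2\pi)^d}.
\]
It is asymptotic to a multiple of $|x|^{2-d}$. A \emph{system of slots} is a finite set $I$ with positions $x_i\in\mZ^d$, $i\in I$, such that each site carries at most $M$ slots. A configuration $\eta\in\{0,1\}^I$ has $|\eta|=\sum_i\eta_i$ particles. Given an inverse temperature $\beta>0$ and an external field $V\in\mR^I$, its weight is
\begin{equation}\label{e.weight}
\exp\Bigl(-\frac\beta2\sum_{i\ne j}\eta_i\eta_jG(x_i-x_j)-\sum_iV_i\eta_i\Bigr).
\end{equation}
Normalizing these weights gives the \emph{grand canonical gas}. Conditioning on $|\eta|=N$ gives the \emph{canonical gas}. Fixing the values of some $\eta_i$ produces a gas of the same kind on the remaining slots, with a different field.

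For $M=1$ this is the lattice one-component plasma, and $V$ may contain the potential of any background charge. For $M=2$, subtract one from the number of particles at each site. This gives the two-component gas with charges $-1,0,1$ and single-site weights $z_-,1,z_+$, for any $z_\pm>0$ with $4z_-z_+\le1$.

\paragraph{Periodic gas}
On the torus $\mT_n=(\mZ/n\mZ)^d$, $n\ge3$, the canonical gas is defined in the same way, with $G$ replaced by
\[
G_n(x)=n^{-d}\sum_{\xi\in(2\pi/n)\mT_n\setminus\{0\}}\frac{\cos(\xi\cdot x)}{\lambda(\xi)}.
\]
For fixed $x$ we have $G_n(x)-G_n(0)\to G(x)-G(0)$. Indeed, these are Riemann sums of a bounded function that is continuous away from the origin. \emph{Periodic jellium} is the canonical gas on $\mT_n$ with $M$ slots at every site and $V=0$. We extend it periodically to $\mZ^d$.

\section{Comparison of the Coulomb gas to Poisson pp}\label{s.main}

\begin{thm}\label{t.main}
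There exists $\beta_0=\beta_0(d,M)>0$ such that the following holds for all $0<\beta\le\beta_0$.
\begin{enumerate}
\item[(i)] For every system of slots, every external field and every $N$, the canonical and the grand canonical gas are NA.
\item[(ii)] Let $0<\rho<M$. Every weak limit point of periodic jellium on $\mT_n$ with $N_n$ particles, where $N_n/n^d\to\rho$, is $\mZ^d$-invariant, has density $\rho$ and is NA.
\end{enumerate}
\end{thm}

We derive the theorem from an inequality for a Gaussian field. Let $E$ be the set of edges of $\mT_n$, each with a fixed orientation, and let $\cP$ be the set of plaquettes (unit squares). For $t>0$ put
\[
k(a)=e^{-a^2/2t}.
\]
Given $\theta\in(\mR/2\pi\mZ)^{\mT_n}$, call $a\in\mR^E$ a \emph{vortex-free lift} of $\theta$ if $a_e\equiv\theta_y-\theta_x \pmod{2\pi}$ for every edge $e=(x,y)$, and the circulation of $a$ around every plaquette is zero. For a bounded function $F$ of $\theta$, define
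\begin{equation}\label{e.bracket}
\langle F\rangle=\int F(\theta)\sum_{a\ \text{vortex-free lift of }\theta}\ \prod_{e\in E}k(a_e)\;d\theta .
\end{equation}

\begin{prop}\label{p.key}
There exists $t_0=t_0(d,M)\in(0,1/4]$ such that
\[
\Bigl\langle\prod_{x\in\mT_n}(\sin\theta_x)^{\alpha_x}(\cos\theta_x)^{\alpha'_x}\Bigr\rangle\ge0
\]
for all $t\le t_0$, all $n\ge3$, and all non-negative integers with $\alpha_x+\alpha'_x\le M$.
\end{prop}

The proof is given in Section~\ref{s.field}. The link with the gas is the following standard computation. For $q\in\mZ^{\mT_n}$ write $\cE(q)=\sum_{x,y}q_xq_yG_n(x-y)$, and put
\[
\varepsilon_n=\sum_{z\in\mZ^d\setminus\{0\}}\exp(-2\pi^2n^{d-2}|z|^2/t).
\]
As $d\ge3$, this decays at least exponentially in $n$.

\begin{lem}\label{l.gauss}
There is $A=A(n,d,t)>0$ such that, for all $q\in\mZ^{\mT_n}$,
\[
\langle e^{iq\cdot\theta}\rangle=A\,\1\Bigl\{\sum_xq_x=0\Bigr\}\,e^{-t\cE(q)/2}\,\Theta(q),
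\]
where $\Theta(q)$ is real and $|\Theta(q)-1|\le\varepsilon_n$.
\end{lem}

\begin{proof}
A vortex-free lift has a well-defined circulation $2\pi z_j\in2\pi\mZ$ around the torus in each direction $j$. Hence the pairs $(\theta,a)$ are parametrized by $z\in\mZ^d$ and by $\gamma\in\mR^{\mT_n}$, taken modulo constants in $2\pi\mZ$, through
\[
\theta_x\equiv\gamma_x+2\pi z\cdot x/n,\qquad a_{(x,x+e_j)}=\gamma_{x+e_j}-\gamma_x+2\pi z_j/n .
\]
We have $\sum_ea_e^2=\sum_e(\nabla_e\gamma)^2+4\pi^2n^{d-2}|z|^2$. Integration over the constant part of $\gamma$ gives the indicator. The orthogonal part of $\gamma$ is Gaussian with covariance $tG_n$ and gives $e^{-t\cE(q)/2}$. What remains is
\[
\Theta(q)=\sum_{z\in\mZ^d}e^{-2\pi^2n^{d-2}|z|^2/t}\cos\Bigl(\frac{2\pi}{n}\,z\cdot\sum_xq_xx\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\beta_0=2t_0$ and $t=\beta/2$. Take $n$ so large that $\varepsilon_n\le1/3$. Consider a canonical gas on $\mT_n$, with arbitrary slots, field and $N$. For $\sigma\in\mZ^I$ put $q(\sigma)_x=\sum_{l:x_l=x}\sigma_l$. Since $N$ is fixed, the weight of $\eta$ is proportional to $\exp(-\beta\cE(q(\eta))/2-V\cdot\eta)$.

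Fix two slots $i\neq j$, and let $Z_{ab}$ be the total weight of the configurations with $\eta_i=a$ and $\eta_j=b$. We claim that
\begin{equation}\label{e.rayleigh}
Z_{11}Z_{00}\le(1+3\varepsilon_n)\,Z_{10}Z_{01}.
\end{equation}
Consider the pairs $(\eta,\eta')$ of $N$-particle configurations with a prescribed sum $s=\eta+\eta'$, where $s_i=s_j=1$. Let $S=\{l:s_l=1\}$. These pairs correspond bijectively, through $\sigma=\eta-\eta'$, to the vectors $\sigma\in\{\pm1\}^S$ with zero sum. By the parallelogram identity for $\cE$, the product of the two weights equals $e^{-t\cE(q(\sigma))/2}$ times a factor that depends only on $s$. Now
\[
-\sum_{\sigma\in\{\pm1\}^S}\sigma_i\sigma_j\,e^{iq(\sigma)\cdot\theta}
=2^{|S|}\sin\theta_{x_i}\sin\theta_{x_j}\prod_{l\in S\setminus\{i,j\}}\cos\theta_{x_l},
\]
where the $i$ in the exponent is the imaginary unit. At most $M$ factors on the right involve any one site. Apply $\langle\cdot\rangle$, Proposition~\ref{p.key} and Lemma~\ref{l.gauss}. With sums restricted to $\sigma$ of zero sum, we get
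\[
(1-\varepsilon_n)\sum_{\sigma_i=\sigma_j}e^{-t\cE(q(\sigma))/2}\le(1+\varepsilon_n)\sum_{\sigma_i\ne\sigma_j}e^{-t\cE(q(\sigma))/2}.
\]
Restore the factor depending on $s$ and sum over $s$. The two sums become $2Z_{11}Z_{00}$ and $2Z_{10}Z_{01}$, which proves~\eqref{e.rayleigh}.

Inequality~\eqref{e.rayleigh} also holds after fixing any of the variables, since this only changes the slots, the field and $N$. Lemma~\ref{l.FM} therefore gives
\begin{equation}\label{e.almostNA}
\Cov(F,F')\le3|I|^3\varepsilon_n
\end{equation}
for increasing $[0,1]$-valued functions $F,F'$ of disjoint sets of slots.

For periodic jellium $|I|=Mn^d$, so the right side of~\eqref{e.almostNA} tends to zero. Invariance and density pass to the limit as well. This proves (ii).

Next, fix a system of slots in $\mZ^d$ and view it in $\mT_n$ for large $n$. Adding a constant to the potential does not change a canonical gas. So the gas on $\mT_n$ converges to the canonical gas on $\mZ^d$, and the latter is NA by~\eqref{e.almostNA}.

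For the grand canonical gas, add $2L$ slots with zero field and take $N=L\ge|I|$. Send the new slots to infinity so that their mutual distances also diverge. Since $G$ vanishes at infinity, the marginal on $I$ converges to the law with weights~\eqref{e.weight} multiplied by $\binom{2L}{L-|\eta|}$. As $L\to\infty$, this law converges to the grand canonical gas. This proves (i).
\end{proof}

We now pass to pp on $\mR^d$. For each site $x$ choose a probability measure $\nu_x$ on the cell $x+[0,1)^d$. Let the $X_i$ have laws $\nu_{x_i}$ and be independent of each other and of $\eta$. Put
\[
\Phi=\sum_i\eta_i\,\delta_{X_i}.
\]
For $M=1$ this describes the Gibbs pp in an arbitrary external potential whose pair potential is $G(\lfloor x\rfloor-\lfloor y\rfloor)$ for points in different cells and $+\infty$ for points in the same cell. Let $\Phi^{ind}$ be the perturbed lattice obtained by replacing the $\eta_i$ with independent variables of the same means.

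\begin{cor}\label{c.dcx}
Let $\eta$ be any of the gases in Theorem~\ref{t.main}. Then $\Phi$ is NA and
\[
\Phi\le_{dcx}\Phi^{ind}\le_{dcx}\Phi^{Poi},
\]
where $\Phi^{Poi}$ is the Poisson pp with the mean measure of $\Phi$. In particular, $\Phi$ is weakly sub-Poisson.
\end{cor}

\begin{proof}
Only finitely many slots affect the counts in given bBs $B_1,\dots,B_k$. Let these sets be disjoint, and let $F,F'$ be bounded increasing functions of disjoint groups of the counts. Given $X=(X_i)$, they are increasing functions of disjoint sets of the $\eta_i$. Hence $\sE(FF'\mid X)\le\sE(F\mid X)\,\sE(F'\mid X)$. The last two factors are increasing functions of disjoint parts of the NA family $(\1\{X_i\in B_l\})_{i,l}$. Taking expectations shows that $\Phi$ is NA.

The first $dcx$ inequality is the known passage from NA to the supermodular order~\cite{CV}. For a $dcx$ function $f$, let $\psi(\eta)=\sE(f(\Phi(B_1),\dots,\Phi(B_k))\mid\eta)$. The increment $D_i\psi$ of $\psi$ in $\eta_i$ is increasing in the other variables. Replacing $\eta_i$ by an independent copy changes $\sE\psi$ by $-\Cov(\eta_i,D_i\psi)\ge0$, and it preserves NA. We replace the variables one at a time.

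Finally, a sum of independent Bernoulli variables is smaller in convex order than a Poisson variable of the same mean. The second inequality thus follows from \cite[Section~4.1]{BY}.
\end{proof}

\subsubsection*{Counterexamples.}
\emph{Low temperature.} Put two particles on the four corners of a unit square, with $M=1$ and $V=0$. Let $\kappa=G(e_1)-G(e_1+e_2)$, which is positive. Each corner is occupied with probability $1/2$. A given diagonal is occupied with probability $1/(2+4e^{-\beta\kappa})$, and this exceeds $1/4$ when $e^{\beta\kappa}>2$. The gas is then neither NA nor weakly sub-Poisson.

\emph{No cutoff.} Take the potential $|x-y|^{2-d}$ in $\mR^d$, and confine two particles to tiny neighbourhoods of the corners of a square of side $r$. The same computation applies, with $\kappa=(1-2^{1-d/2})r^{2-d}$. Letting $r\to0$ shows that, in the continuum, NA in all external fields fails at every temperature.

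\emph{Finite range.} Replace $G$ by any even potential of finite range that is not identically zero off the origin. Let $v$ be a longest vector in its support, and consider the grand canonical gas on the sites $0,v,2v$. Given $\eta_v$, the variables $\eta_0$ and $\eta_{2v}$ are independent, and their means are strictly monotone in $\eta_v$ in the same direction. So $\Cov(\eta_0,\eta_{2v})>0$ for every $\beta>0$. Thus Theorem~\ref{t.main}(i) fails for every such potential.

\section{Sines and cosines of the free field}\label{s.field}

In this section we prove Proposition~\ref{p.key}. We assume $t\le1/4$ and denote by $F$ the product of sines and cosines in its statement.

\subsection{Folding}

Let $\Gamma$ be the group of maps $\gamma\mapsto\pm\gamma+\pi l$, $l\in\mZ$. It is generated by the reflections in the endpoints of the interval $J=(0,\pi/2)$, which is a fundamental domain. Folding $\mR$ onto $[0,\pi/2]$ does not increase distances, so
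\begin{equation}\label{e.fold}
|hu'-u|\ge|u'-u|\qquad(u,u'\in J,\ h\in\Gamma).
\end{equation}
Define characters $\chi_s,\chi_c:\Gamma\to\{\pm1\}$ by $\sin(h\gamma)=\chi_s(h)\sin\gamma$ and $\cos(h\gamma)=\chi_c(h)\cos\gamma$. Their common kernel $\Gamma_0$ consists of the translations by multiples of $2\pi$. The quotient $\bar\Gamma=\Gamma/\Gamma_0$ is isomorphic to $(\mZ/2\mZ)^2$. We write $\bar h$ for the class of $h$. Below, $m$ and $m_e$ range over the four characters $1,\chi_s,\chi_c,\chi_s\chi_c$.

Outside a null set, each angle can be written uniquely as $\theta_x=v_xu_x$, with $u_x\in J$ and $v_x\in\bar\Gamma$. Then
\[
F(\theta)=\prod_x\chi_x(v_x)f_x(u_x),\qquad \chi_x=\chi_s^{\alpha_x}\chi_c^{\alpha'_x},\quad f_x(u)=(\sin u)^{\alpha_x}(\cos u)^{\alpha'_x}>0 .
\]

Choose representatives $g_x\in\Gamma$ of the $v_x$. For an edge $e=(x,y)$, the numbers $a_e\equiv\theta_y-\theta_x$ are parametrized bijectively by the elements $h_e\in\Gamma$ with $\bar h_e=v_xv_y$, through
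\[
a_e=g_xh_eu_y-g_xu_x .
\]
In particular $|a_e|=|h_eu_y-u_x|$. Attach $h_e^{-1}$ to the reversed edge, and let $h_p$ be the ordered product of these elements around a plaquette $p$.

Number the vertices of $p$ cyclically, so that $h_p=h_0h_1h_2h_3$, and write $g_lh_l=\tau_lg_{l+1}$ with $\tau_l\in\Gamma_0$. The circulation of $a$ around $p$ is the sum of the four translation lengths of the $\tau_l$. Also $g_0h_p=\tau_0\tau_1\tau_2\tau_3g_0$. Hence $h_p\in\Gamma_0$, and the circulation vanishes if and only if $h_p=\id$. For an arbitrary $h\in\Gamma^E$, define the \emph{vortex indicator}
\[
\omega_p(h)=\1\{h_p\in\Gamma_0\setminus\{\id\}\}.
\]
It does not depend on the starting point or the orientation of $p$, since $\Gamma_0$ is normal. We have shown that
\[
\langle F\rangle=\int_{J^{\mT_n}}\sum_{v}\sum_{h\in\Gamma^E}\prod_x\chi_x(v_x)f_x(u_x)\prod_{e=(x,y)}\1\{\bar h_e=v_xv_y\}\,k(h_eu_y-u_x)\prod_{p}(1-\omega_p(h))\,du .
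\]

Now insert $\1\{\bar h_e=v_xv_y\}=\frac14\sum_{m_e}m_e(h_e)m_e(v_x)m_e(v_y)$. The sum over $v_x$ equals $4$ if $\chi_x\prod_{e\ni x}m_e$ is the trivial character, and it vanishes otherwise. Therefore $\langle F\rangle$ is a linear combination, with non-negative coefficients, of the numbers
\begin{equation}\label{e.Zm}
Z_{\mathbf m}=\int_{J^{\mT_n}}\prod_xf_x(u_x)\sum_{h\in\Gamma^E}\ \prod_{e=(x,y)}m_e(h_e)\,k(h_eu_y-u_x)\prod_p(1-\omega_p(h))\,du ,
\end{equation}
where $\mathbf m=(m_e)_{e\in E}$. All the sums converge absolutely. It is enough to prove that \emph{every} $Z_{\mathbf m}$ is positive, and we fix $\mathbf m$ from now on.

Without the last product in~\eqref{e.Zm}, the sum over $h$ would factorize into the kernels
\[
p_m(u,u')=\sum_{h\in\Gamma}m(h)\,k(hu'-u).
\]
Call an endpoint of $J$ \emph{absorbing} for $m$ if $m$ equals $-1$ on the reflection in that endpoint. By the method of images, $p_m$ is $\sqrt{2\pi t}$ times the transition density at time $t$ of Brownian motion on $J$, killed at the absorbing endpoints and reflected at the others. It is symmetric and positive on $J^2$.

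Let $\delta_m(u)$ be the minimum of $1$ and the distances from $u$ to the absorbing endpoints, and put $J_t=[\sqrt t,\pi/2-\sqrt t]$. Lemma~\ref{l.kernel} states that
\begin{align}
p_m(u,u')&\le Ct^{-1}\,\delta_m(u')\,k(u-u') &&(u,u'\in J),\label{e.upper}\\
p_m(u,u')&\ge c\,\delta_m(u')\,k(u-u') &&(u\in J_t,\ u'\in J).\label{e.lower}
\end{align}

\subsection{Absorbing the vortices}

For $P\subset\cP$, let $E(P)$ be the set of edges of the plaquettes in $P$. Expanding the last product in~\eqref{e.Zm} gives $Z_{\mathbf m}=\sum_P\int W_P(u)\,du$, where
\begin{align*}
W_P(u)={}&\prod_xf_x(u_x)\prod_{e=(x,y)\notin E(P)}p_{m_e}(u_x,u_y)\\
&\times(-1)^{|P|}\sum_{h\in\Gamma^{E(P)}}\ \prod_{e=(x,y)\in E(P)}m_e(h_e)\,k(h_eu_y-u_x)\prod_{p\in P}\omega_p(h).
\end{align*}
The term $W_\emptyset$ is positive. The other terms have either sign, and they need not be pointwise small compared with $W_\emptyset$. They become small once we integrate over a neighbourhood of $P$.

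We use the difference estimate for discrete harmonic functions \cite[Theorem~6.3.8]{LL}. It provides an integer $K=K(d)\ge2$ with the following property. If $w:\mZ^d\to[0,\pi/2]$ is harmonic at all sites within $\ell^\infty$-distance $K$ of $x$, then $|w_x-w_y|\le\pi/8$ for every neighbour $y$ of $x$. By periodic extension, this also holds on $\mT_n$.

Let $R(P)$ be the set of sites within $\ell^\infty$-distance $K$ of a vertex of a plaquette in $P$. Call two distinct plaquettes $p,p'$ \emph{adjacent} if $R(\{p\})$ and $R(\{p'\})$ intersect or are joined by an edge. The degrees of this graph on $\cP$ are bounded in terms of $d$. Connectedness of sets of plaquettes refers to this graph.

Let $Q\subset\cP$ be non-empty and connected, and let $R=R(Q)$. Obtain $W_Q^R$ and $W_\emptyset^R$ from $W_Q$ and $W_\emptyset$ by discarding the factors that involve no variable $u_x$ with $x\in R$. Define
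\begin{equation}\label{e.zeta}
\zeta_Q(u)=\frac{\int_{J^R}W_Q^R\,du_R}{\int_{J^R}W_\emptyset^R\,du_R}.
\end{equation}
This is a function of the variables on the outer boundary of $R$ only.

Suppose that $P$ has connected components $Q_1,\dots,Q_r$. The sets $R(Q_l)$ are disjoint, and no edge joins two of them. So, for fixed $u$ outside $R(P)$, the integrals of $W_P$ and of $W_\emptyset$ over $u_{R(P)}$ both factorize over the components. Their ratio is $\prod_l\zeta_{Q_l}(u)$, which does not depend on $u_{R(P)}$. Consequently $\int W_P\,du=\int W_\emptyset\prod_l\zeta_{Q_l}\,du$. Summing over $P$ yields
\begin{equation}\label{e.polymer}
Z_{\mathbf m}=\int W_\emptyset(u)\,\Xi(u)\,du,\qquad \Xi(u)=\sum_{P\subset\cP}\ \prod_{Q\text{ component of }P}\zeta_Q(u).
\end{equation}
For each fixed $u$, the number $\Xi(u)$ is a polymer partition function with real activities. The next lemma shows that these activities are small, whatever the boundary values are.

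\begin{lem}\label{l.small}
Uniformly in $n$, $\mathbf m$, $u$ and the connected set $Q$,
\[
|\zeta_Q(u)|\le\bigl(t^{-C}e^{-c/t}\bigr)^{|Q|}.
\]
\end{lem}

\begin{proof}
Let $E_R$ be the set of edges with at least one endpoint in $R$. Both $|R|$ and $|E_R|$ are at most $C|Q|$. Since $t\le1/4$, constants can be absorbed into powers of $t$. Put $\cD(u)=\sum_{e\in E_R}(\nabla_eu)^2$.

Fix $u$ outside $R$, and let $w$ be its harmonic extension into $R$. If $R=\mT_n$, take $w\equiv\pi/4$. Then $w$ takes values in $[0,\pi/2]$. For every choice of $u_R$,
\begin{equation}\label{e.pyth}
\cD(u)=\cD(w)+\cD(u-w).
\end{equation}
By the choice of $K$, every edge $e\in E(Q)$ has both endpoints in $R$ and satisfies $|\nabla_ew|\le\pi/8$. We compare both integrals in~\eqref{e.zeta} with the positive number
\[
\Lambda=e^{-\cD(w)/2t}\prod_{e=\{x,y\}:\ x\in R,\ y\notin R}\delta_{m_e}(u_y).
\]

\emph{The denominator.} Restrict each $u_x$, $x\in R$, to the set $\{s\in J_t:|s-w_x|\le3\sqrt t\}$, which has length at least $\sqrt t$. On this set $f_x(u_x)\ge(2\sqrt t/\pi)^M$ and $\delta_m(u_x)\ge\sqrt t$ for all $m$. Moreover $\cD(u-w)\le36\,t\,|E_R|$. Apply~\eqref{e.lower} to each edge of $E_R$, with the first argument taken at an endpoint in $R$, and use~\eqref{e.pyth}. We get
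\begin{equation}\label{e.den}
\int W_\emptyset^R\,du_R\ge t^{C|Q|}\Lambda .
\end{equation}

\emph{The numerator.} Fix $u_R$ and $h\in\Gamma^{E(Q)}$ with $\omega_p(h)=1$ for all $p\in Q$. Put $r_e=|h_eu_y-u_x|$ for $e=(x,y)\in E(Q)$, and $r_e=|\nabla_eu|$ for the other edges of $E_R$. By~\eqref{e.fold}, $r_e\ge|\nabla_eu|$ for all $e$. So~\eqref{e.pyth} gives
\begin{equation}\label{e.gain}
\sum_{e\in E_R}r_e^2-\cD(w)=\sum_{e\in E_R}\bigl(r_e^2-2\nabla_eu\,\nabla_ew+(\nabla_ew)^2\bigr)\ge\sum_{e\in E_R}\bigl(r_e-|\nabla_ew|\bigr)^2 .
\end{equation}

Call $e\in E(Q)$ \emph{long} if $r_e\ge\pi/2$. For $p\in Q$, the translation $h_p$ moves every point by at least $2\pi$. The $h_e$ are isometries, so the triangle inequality gives $\sum_{e\in p}r_e\ge2\pi$. Thus every plaquette of $Q$ has a long edge. Each edge lies in $2d-2$ plaquettes, so there are at least $|Q|/(2d-2)$ long edges.

On a long edge $|\nabla_ew|\le r_e/4$, so its term on the right of~\eqref{e.gain} is at least $r_e^2/2$. On such an edge we also have $e^{-r_e^2/4t}\le e^{-\pi^2/32t}e^{-r_e^2/2}$. Hence
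\[
\prod_{e\in E_R}k(r_e)\le e^{-\cD(w)/2t}\,e^{-c|Q|/t}\prod_{e\in E(Q)}\bigl(\1\{r_e<\pi/2\}+e^{-r_e^2/2}\bigr).
\]
An orbit of $\Gamma$ has at most two points in any half-open interval of length $\pi$. So the sum of the last product over all $h\in\Gamma^{E(Q)}$ is at most $C^{|Q|}$.

Use $f_x\le1$, and apply~\eqref{e.upper} to the edges of $E_R\setminus E(Q)$. Keep the factor $\delta_{m_e}(u_y)$ when $y\notin R$, and bound it by $1$ otherwise. Integration over $u_R$ then gives
\[
\int|W_Q^R|\,du_R\le t^{-C|Q|}\,e^{-c|Q|/t}\,\Lambda .
\]
Dividing by~\eqref{e.den} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key}]
The bound $t^{-C}e^{-c/t}$ tends to zero with $t$. By Lemma~\ref{l.small} and Lemma~\ref{l.polymer}, there is $t_0(d,M)$ such that $\Xi(u)>0$ for all $u$ whenever $t\le t_0$. By~\eqref{e.polymer}, every $Z_{\mathbf m}$ is then positive. Hence $\langle F\rangle\ge0$.
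\end{proof}

\begin{rem}
The proof uses no decay of correlations, either for the gas or for the positive weight $W_\emptyset$. This is why it tolerates arbitrary external fields, for which the Debye length may vary without bound from place to place. What it uses is that the folded field is bounded. Its harmonic extension is then nearly flat away from the boundary, while a vortex forces a jump of fixed size.
\end{rem}

\section{Applications and further research}\label{s.app}

Throughout this section $\beta\le\beta_0$.

\subsection{Screening and concentration}

Screening is usually expressed by a sum rule for correlation functions. Theorem~\ref{t.main} gives a version that holds configuration by configuration.

\begin{cor}\label{c.screen}
Consider a canonical gas with $0<N<|I|$ and a slot $i$. The gas conditioned on $\eta_i=0$ and the gas conditioned on $\eta_i=1$ can be coupled so that the second is obtained from the first by moving exactly one particle to $i$. Moreover,
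\[
\sum_{j\ne i}|\Cov(\eta_i,\eta_j)|=\Var(\eta_i)\le\tfrac14 .
\]
\end{cor}

\begin{proof}
By NA, the first law stochastically dominates the second on $I\setminus\{i\}$. Strassen's theorem gives a monotone coupling. The two configurations have $N$ and $N-1$ particles there, so they differ in exactly one slot. For the identity, note that the covariances are non-positive and that $\Cov(\eta_i,|\eta|)=0$.
\end{proof}

The corollary remains true after fixing any other variables. This is the stochastic covering property of Pemantle and Peres. By their concentration theorem \cite[Theorem~3.1]{PP}, every function $f$ of the canonical gas that is $1$-Lipschitz for the Hamming distance satisfies
\[
\sP(f-\sE f\ge a)\le e^{-a^2/8N},\qquad a>0 .
\]

\subsection{Continuum percolation}

Let $\eta$ be a limit of periodic jellium of density $\rho$, and let the $\nu_x$ be uniform. Shift $\Phi$ by an independent vector that is uniform on $[0,1)^d$. The result $\Phi_\rho$ is a simple stationary pp on $\mR^d$. Write $r_c(\Phi_\rho)$ for the critical radius of its Boolean model.

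\begin{cor}
For every $0<\rho<M$, the pp $\Phi_\rho$ is sub-Poisson and
\[
c\,\rho^{-1/d}\le r_c(\Phi_\rho)\le C\,\rho^{-1/d}.
\]
\end{cor}

\begin{proof}
Given the shift, Corollary~\ref{c.dcx} shows that $\Phi_\rho$ is $dcx$ smaller than the homogeneous Poisson pp of intensity $\rho$. Averaging over the shift preserves this. By~\cite{BY2}, every simple, stationary, weakly sub-Poisson pp of intensity $\rho$ satisfies the stated bounds, with constants that depend only on $d$.
\end{proof}

\subsection{Further research}

The main problem left open is the continuum one-component plasma in dimension $d\ge3$. The second counterexample rules out NA in all external fields, but we expect NA for homogeneous jellium at weak coupling. Our proof uses the reflection symmetry of the nearest-neighbour field and does not cover that case.

On the lattice, we do not know the optimal $\beta_0$, nor whether the gas is strongly Rayleigh in the sense of~\cite{BBL}. The latter question is close to the low-temperature Lee--Yang question raised in~\cite{NW}. We have also not addressed the uniqueness of the limit in Theorem~\ref{t.main}(ii).

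\appendix
\section{Appendix}

For $\varepsilon=0$, the first lemma is the theorem of Feder and Mihail~\cite{FM}. We repeat their argument and keep track of the error.

\begin{lem}\label{l.FM}
Let $\mu$ be a probability measure on $\{\eta\in\{0,1\}^I:|\eta|=N\}$ that charges every point, and let $\varepsilon\ge0$. Suppose that $\mu$, and every measure obtained from it by fixing some coordinates, satisfies $\mu_{11}\mu_{00}\le(1+\varepsilon)\mu_{10}\mu_{01}$ for each pair of distinct free coordinates. Here $\mu_{ab}$ is the probability that the pair equals $(a,b)$. Then
\[
\Cov(F,F')\le|I|^3\varepsilon
\]
for all increasing $[0,1]$-valued functions $F,F'$ of disjoint sets of coordinates.
\end{lem}

\begin{proof}
Put $\ell=|I|$. We may assume $0<N<\ell$. Write $\Delta_iF=\sE(F\mid\eta_i=1)-\sE(F\mid\eta_i=0)$. We first show, by induction on $\ell$, that
\begin{equation}\label{e.FM1}
\Delta_iF\le\ell\varepsilon\quad\text{if $F$ does not depend on $\eta_i$.}
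\end{equation}
If $N=1$ or $N=\ell-1$, then $\Delta_iF\le0$. Indeed, one of the two conditional laws is concentrated on the smallest, respectively the largest, configuration of the other coordinates.

Otherwise, given $\eta_i=1$, the other coordinates have a constant sum. So one of them, $\eta_j$, has a non-negative conditional covariance with $F$. Put $F_{ab}=\sE(F\mid\eta_i=a,\eta_j=b)$ and $\pi_a=\sP(\eta_j=1\mid\eta_i=a)$. Then $0\le F_{11}-F_{10}\le1$, and the hypothesis gives $\pi_1-\pi_0\le\varepsilon$. By the induction hypothesis,
\[
\Delta_iF=(\pi_1-\pi_0)(F_{11}-F_{10})+\pi_0(F_{11}-F_{01})+(1-\pi_0)(F_{10}-F_{00})\le\varepsilon+(\ell-1)\varepsilon .
\]

We now prove the lemma by a second induction on $\ell$. Let $F$ depend on a non-empty set $A$ of coordinates and $F'$ on its complement. For $j\notin A$, inequality~\eqref{e.FM1} gives $\Cov(F,\eta_j)\le\ell\varepsilon$. Since $\sum_j\Cov(F,\eta_j)=0$, some $j\in A$ has $\Cov(F,\eta_j)\ge-\ell^2\varepsilon$. For this $j$,
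\[
\Cov(F,F')=\sE\,\Cov(F,F'\mid\eta_j)+\Cov(F,\eta_j)\,\Delta_jF' .
\]
The two factors of the last term lie in $[-\ell^2\varepsilon,1]$ and $[-1,\ell\varepsilon]$, so their product is at most $\ell^2\varepsilon$. The first term is at most $(\ell-1)^3\varepsilon$ by induction.
\end{proof}

\begin{lem}\label{l.kernel}
Inequalities~\eqref{e.upper} and~\eqref{e.lower} hold for $0<t\le1/4$ and all four characters $m$.
\end{lem}

\begin{proof}
Let $u,u'\in[0,\pi/2]$ and $r_h=|hu'-u|$. At most six $h\in\Gamma$ have $r_h\le\pi$, and for these $k(r_h)\le k(u-u')$ by~\eqref{e.fold}. For the others, $r_h^2-(u-u')^2\ge3r_h^2/4$. Hence $\sum_h(1+r_h)k(r_h)\le Ck(u-u')$, which gives
\[
p_m(u,u')+t\,|\partial_{u'}p_m(u,u')|\le C\,k(u-u').
\]
This proves~\eqref{e.upper} when $\delta_m(u')\ge t$. If $\delta_m(u')<t$, integrate the derivative from the nearest absorbing endpoint, where $p_m(u,\cdot)$ vanishes. Along this segment $k(u-\cdot)\le e^{\pi/2}k(u-u')$, and~\eqref{e.upper} follows.

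We turn to~\eqref{e.lower}. It is clear for $m=1$, since all terms of $p_m$ are then positive. Otherwise, the symmetry $u\mapsto\pi/2-u$ allows us to assume that $0$ is absorbing and, if both endpoints are absorbing, that $u'\le\pi/4$. Put $b=\pi/2$ if both endpoints are absorbing, and $b=\pi$ otherwise. In either case $\max(u,u')\le b-\sqrt t$.

Let $\tilde p$ be $\sqrt{2\pi t}$ times the transition density of Brownian motion killed on leaving $(0,b)$. Then $p_m(u,u')$ equals $\tilde p(u,u')$ in the first case, and $\tilde p(u,u')+\tilde p(u,\pi-u')$ in the second. So $p_m(u,u')/k(u-u')$ is at least the probability that a Brownian bridge of duration $t$ from $u$ to $u'$ stays in $(0,b)$.

This bridge stays positive with probability $1-e^{-2uu'/t}\ge c\,\delta_m(u')$, because $u\ge\sqrt t\ge t$. Conditioned to stay positive, it is a three-dimensional Bessel bridge. Thus it is the norm of a three-dimensional Brownian bridge between random points of norms $u$ and $u'$. This norm is at most $\max(u,u')+\sup_s|B_s|$, where $B$ is a three-dimensional bridge of duration $t$ from $0$ to $0$. By scaling, the event $\sup_s|B_s|<\sqrt t$ has a positive probability that does not depend on $t$. On this event the path stays below $b$.
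\end{proof}

The last lemma is a standard criterion for polymer partition functions. Its proof is Dobrushin's induction~\cite{Do}.

\begin{lem}\label{l.polymer}
Let $\cP$ be the vertex set of a finite graph with degrees at most $D\ge1$. To each non-empty connected $Q\subset\cP$ attach a real number $\zeta_Q$ with $|\zeta_Q|\le\varepsilon^{|Q|}$, where $eD2^{D+1}\varepsilon\le1/3$. Then, for every $A\subset\cP$,
\[
\Xi_A:=\sum_{P\subset A}\ \prod_{Q\text{ component of }P}\zeta_Q>0 .
\]
\end{lem}

\begin{proof}
We have $\Xi_\emptyset=1$. We show by induction on $|A|$ that $\Xi_A\ge\frac12\Xi_{A\setminus\{p\}}>0$ for all $p\in A$. Let $Q^+$ be the union of $Q$ and its neighbours. Splitting according to the component of $p$ gives
\[
\Xi_A=\Xi_{A\setminus\{p\}}+\sum_{Q\ \text{connected},\ p\in Q\subset A}\zeta_Q\,\Xi_{A\setminus Q^+}.
\]
By induction, $0<\Xi_{A\setminus Q^+}\le2^{(D+1)|Q|}\,\Xi_{A\setminus\{p\}}$. At most $(eD)^j$ connected sets of size $j$ contain $p$. So the sum is at most $\sum_{j\ge1}3^{-j}\,\Xi_{A\setminus\{p\}}=\frac12\Xi_{A\setminus\{p\}}$ in absolute value.
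\end{proof}

\end{document}
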